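\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ga}{\gamma}
\newcommand{\cga}{\check\gamma}
\newcommand{\tga}{\tilde\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\fy}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\vt}{\vartheta}
\newcommand{\p}{\partial}
\newcommand{\I}{\infty}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\lec}{\lesssim}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
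\newcommand{\EQ}[1]{\begin{equation}\begin{split}#1\end{split}\end{equation}}

\title[Global regularity for the 2D critical half-wave equation]
{Global regularity for \\ the radial 2D critical half-wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the defocusing cubic half-wave equation in two space dimensions,
which is energy critical, is globally well-posed for radial data of any size in
$H^m$, $m>1$. A radial wave that focuses at the origin follows the cubic
Szeg\H o dynamics for a logarithmically long time, so the nonlinearity cannot be
treated as a perturbation. We show that the Lax pair of the Szeg\H o equation
survives up to trace class errors, and that these errors are integrable in time
by a new Morawetz estimate. This gives a logarithmic inequality with an
arbitrarily small constant, which excludes both concentration of the energy and
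loss of regularity.
\end{abstract}

\subjclass[2020]{35Q55, 35B33, 35B45, 37K10, 47B35}
\keywords{Half-wave equation, energy critical, Morawetz estimate, Hankel
operator, Lax pair, logarithmic inequality}

\maketitle
\tableofcontents

\section{Introduction}
We consider the defocusing cubic half-wave equation
\EQ{\label{HW}
 i\p_tu=|D|u+|u|^2u,\quad u:\R^{1+2}\to\C,\quad u(0)=u_0\in H^m(\R^2),}
where $|D|=\sqrt{-\Delta}$. It conserves the $L^2$ norm and the energy
\EQ{
 E(u)=\int_{\R^2}\Big(\big||D|^{1/2}u\big|^2+\frac12|u|^4\Big)dx.}
Both the equation and $E$ are invariant under
$u\mapsto\la^{1/2}u(\la t,\la x)$, so the problem is energy critical. For $m>1$
the space $H^m$ is an algebra, and \eqref{HW} is locally well-posed. A solution
continues as long as its $H^m$ norm stays bounded, and
\EQ{\label{Gron}
 \|u(t)\|_{H^m}\le\|u(t_0)\|_{H^m}
 \exp\Big(C\int_{t_0}^t\|u\|_{L^\I}^2\,dt'\Big).}
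The question is whether every such solution is global. We first review what is
known for general powers, and then describe the integrable equation hidden in
\eqref{HW}.

\subsection{The energy critical half-wave equation}
For the nonlinearity $|u|^{p-1}u$ on $\R^d$, the energy critical power is
$p^*=1+\frac2{d-1}$. When $d=1$ every power is subcritical. The cubic equation
is then globally well-posed \cite{GG2,KLR} by the logarithmic argument of Brezis
and Gallou\"et \cite{BG}, and Ozawa and Visciglia \cite{OV} reached the quartic
one.

For $d\ge2$, the local theory was developed in \cite{BGV,Dinh,HW}. Bellazzini,
Georgiev and Visciglia \cite{BGV} solved the radial problem in $H^1$ locally for
$p<p^*$, and globally for $p<1+\frac2d$. Hidano and Wang \cite{HW} lowered the
regularity of the local theory to $H^{1/2+}$. At $p=p^*$ they proved that radial
solutions of small size $\e$ exist up to the time $\exp(c\e^{1-p})$. They also
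showed that this is optimal for the nonlinearity $i|\Re u|^p$, so that global
existence must depend on the structure of the equation. In the focusing case,
small data scattering fails in the energy space at $p=p^*$ \cite{BGLV}.

This is in contrast with the energy critical wave equation \cite{Gr}, and with
the radial energy critical Schr\"odinger equations of order $\alpha>1$ treated
in \cite{GSWZ}, where Strichartz estimates are available at the level of the
energy. To our knowledge, global regularity of large solutions at $p=p^*$ has
been open in every dimension $d\ge2$, with or without symmetry. We settle the
radial case in the plane.

\begin{thm}\label{main}
Let $m>1$ and let $u_0\in H^m(\R^2)$ be radial. Then \eqref{HW} has a unique
global solution $u\in C(\R;H^m)$. Moreover,
\EQ{\label{ST}
 \int_\R|u(t,0)|^2dt+\frac{\pi-2}{4\pi}\int_{\R^{1+2}}\frac{|u|^4}{|x|}\,dxdt
 &\le E(u_0),\\
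 \int_{\R^{1+2}}|u|^6\,dxdt&\le CE(u_0)^2.}
\end{thm}

In particular, radial $H^\I$ data give global smooth solutions. We make no claim
about nonradial data, about $d\ge3$, or about well-posedness in the energy space.

\subsection{The cubic Szeg\H o equation}
A radial wave has amplitude about $|x|^{-1/2}$. If its frequency is $N$, its
passage through the origin contributes a multiple of $\log N$ to the integral in
\eqref{Gron}. There are two obstacles to closing that estimate. The radial
embedding $|x|^{1/2}H^{1/2}\subset L^\I$ fails, which costs a second logarithm.
Even without this loss, the constant in front of $\log N$ is large for large
data.

The logarithm reflects a resonant interaction. In the variable $\log|x|$, an
incoming wave is governed by the cubic Szeg\H o equation
$i\p_t\ga=\Pi(|\ga|^2\ga)$, where $\Pi$ projects onto positive frequencies.
G\'erard and Grellier \cite{GG1} discovered that this equation has a Lax pair.
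The flow preserves the singular values of the Hankel operator with symbol $\ga$,
and they used the trace norm of that operator to bound $\ga$ in $L^\I$. The
theory on the line is due to Pocovnicu \cite{Po1}. The Szeg\H o equation
approximates small one dimensional half-waves for long times \cite{GG2,Po2}. It
has orbits that are unbounded in $H^m$ \cite{Po1}, and so does the half-wave
equation on the line \cite{Chen}.

We use the Lax pair of \cite{GG1} for large solutions, without comparing them to
Szeg\H o solutions. After a normal form in the sense of \cite{Sh,GG2}, the
Hankel operator of the solution evolves by unitary equivalence, up to an error.
The trace norm of the error is bounded by a local smoothing norm at the origin,
which we control by the energy through estimates of Morawetz type \cite{Mo}.
Hence the singular values are uniformly summable, and this removes the first
obstacle. It also shows that a part of the solution with small energy has small
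trace norm. A modified energy in the spirit of \cite{CKSTT} then shows that no
energy reaches infinite frequency in finite time, which removes the second one.

Section 2 contains the notation and the linear estimates. The Morawetz estimates
are proved in Section 3, and the bounds on the Hankel operator in Section 4. In
Section 5 we derive the logarithmic inequality and prove Theorem \ref{main}.

\section{Notation and useful lemmas}
From now on $u\in C([0,T);H^m)$ is a nonzero radial solution of \eqref{HW}. The
letters $N,R,L$ denote dyadic numbers. Implicit constants may depend on
$E=E(u)$. We write $\LR{y}=(1+y^2)^{1/2}$ and $\LR{f,g}=\int f\bar g$. On the
line, $D=-i\p_y$, $\Pi=1_{D>0}$, $\Pi_-=1-\Pi$, and $L^2_\pm$ are the ranges of
these projections. Functions in $L^2_+$ are extended holomorphically to the
upper half-plane.

We fix three real even cut-off functions. The first is
$\vt\in C_c^\I(\{\frac12<|y|<2\})$, normalized by
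\EQ{\label{part}
 \sum_R|y/R|\,\vt(y/R)^6=1\quad(y\ne0).}
The function $\psi_1$ equals $1$ for $\frac12\le|y|\le2$ and is supported in
$\frac13\le|y|\le3$. The function $\psi_2$ equals $1$ on the latter set and is
supported in $\cA=\{\frac14\le|y|\le4\}$.

\subsection{The profile and its local norms}
Let $\tilde u(\rho)=\int_0^\I J_0(r\rho)u(r)r\,dr$ be the Hankel transform of
$u$. The \emph{profile} of $u$ is the function $\ga\in L^2_+$ whose unitary
Fourier transform is $\hat\ga(\rho)=\rho^{1/2}\tilde u(\rho)$ for $\rho>0$. Thus
$\|u\|_{\dot H^\s}^2=2\pi\|\ga\|_{\dot H^\s}^2$. We define $W=W[\ga]$ on the
line by
\EQ{\label{defW}
 W(\pm r)=e^{\pm i\pi/4}r^{1/2}u(r)
 =e^{\pm i\pi/4}\int_0^\I j(r\rho)\hat\ga(\rho)\,d\rho\quad(r>0),}
where $j(x)=x^{1/2}J_0(x)$ is bounded. Equation \eqref{HW} becomes
\EQ{\label{eqga}
 (\p_t+\p_y)\ga=-if,\qquad f=\tfrac12W^*\big(|y|^{-1}|W|^2W\big).}
Here $W^*$ is the adjoint of $W[\cdot]:L^2_+\to L^2(\R)$, and $f$ is the profile
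of $|u|^2u$.

Let $P_N=p(D/N)$, where $p\in C_c^\I(\frac12,2)$ is real and $\sum_NP_N^2=\Pi$.
Put $\ga_N=P_N\ga$. For $0\le\s\le\frac12$, define
\EQ{
 c_\s(R)^2&=\sum_{N\ge1/R}(NR)^{2\s}\int\LR{y/R}^{-4}|\ga_N|^2\frac{dy}R,\\
 n_\s(R)&=c_\s(R)+\sum_{R'\ge R}(R/R')^{1/2}c_0(R').}
The local smoothing norm is, for $0\le\s\le\frac14$,
\EQ{\label{defL}
 \cL_\s=\sum_R\frac{c_\s(R)^2}R\sim\sum_NN^2\int\LR{Ny}^{2\s-2}|\ga_N|^2dy.}
The function $\ga(Rt,Ry)$ solves \eqref{eqga} again, and the scaling takes
$n_\s(R)$ to $n_\s(1)$. We therefore prove local estimates for $R=1$ and omit
$R$ from the notation. At scale $R$, every term in an evolution equation carries
an additional factor $R^{-1}$.

\begin{lem}\label{sum}
We have $n_{1/2}(R)\lec1$, and $\sum_Rn_\s(R)^2\lec1$ for $\s<\frac12$.
Moreover, for $0\le s\le\frac14$, $s\le\s\le\frac12$ and $\e>0$,
\begin{align}
 &n_\s\lec n_s^{(1-2\s)/(1-2s)},\label{intp}\\
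 &\sum_RR^{-1}n_s(R)^{2+\e}\lec_\e\cL_s,\label{sumn}\\
 &R^{-1}n_0(R)^2\lec\cL_0\log(2+1/R)+1.\label{logn}
\end{align}
\end{lem}
\begin{proof}
The first two bounds follow from $\sum_NN\|\ga_N\|_{L^2}^2\lec E$, and
\eqref{intp} from the H\"older inequality. Since $c_s\lec1$, the H\"older
inequality also gives
\[
 n_s(R)^{2+\e}\lec c_s(R)^2+\sum_{R'\ge R}(R/R')^{1+\e/4}c_0(R')^2,
\]
which implies \eqref{sumn}. For \eqref{logn}, apply the Cauchy--Schwarz
inequality to $\sum_{R\le R'\le1}R'^{-1/2}c_0(R')$.
\end{proof}

Put $S\ga(y)=\ga(y)+i\sgn(y)\ga(-y)$. The classical expansion of $J_0$ \cite{Wa}
reads
\[
 j(x)=(2\pi)^{-1/2}\sum_\pm e^{\pm i(x-\pi/4)}(1+a_\pm(x)),\qquad
 |a_\pm^{(k)}(x)|\lec x^{-1-k}\quad(x\gtrsim1).
\]
It has the following consequences for $\psi\in C_c^\I(\R\setminus\{0\})$.
\begin{itemize}
\item[(B1)] On frequencies $\ge\frac12$, the function $\psi(W[\ga]-S\ga)$ is
obtained by applying pseudodifferential operators of order $-1$, with symbols
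compactly supported in $y$, to $\ga$ and $\ga(-\cdot)$.
\item[(B2)] For $N\lec1$, the kernel $K(y,y')$ of $\psi W[P_N\,\cdot\,]$
satisfies $|\p_y^kK|\lec N^{3/2}\LR{Ny'}^{-10}$.
\end{itemize}
We denote $\ga^\sharp=\sum_{N\ge1}P_N\ga_N$ and $\cga=\ga-\ga(i)$.

\begin{lem}\label{loc}
Let $\chi\in C_c^\I(\R)$, $\psi\in C_c^\I(\R\setminus\{0\})$ and
$0\le\s\le\frac12$. For any profile,
\begin{align}
 &\|\chi\ga^\sharp\|_{H^\s}\lec c_\s,\qquad
  \|\chi\cga\|_{H^\s}+\|\psi W\|_{H^\s}\lec n_\s,\label{loc1}\\
 &\|\LR{y}^{-1}\cga\|_{L^2}+\|\Pi_-(\chi\cga)\|_{H^2}\lec n_0,\label{loc2}\\
 &\|\psi(W-S\ga^\sharp)\|_{H^{1+\s}}+\|\psi(W-S\cga)\|_{H^{1+\s}}
  \lec n_\s.\label{loc3}
\end{align}
If $\ga$ solves \eqref{eqga}, then $V=\psi W$ satisfies
\EQ{\label{eqV}
 i\p_tV=|D|V+G,\qquad\|G\|_{L^2}\lec n_0,\qquad
 \|G\|_{H^{\s'}}\lec n_\s\quad(0\le\s'<\s).}
\end{lem}
\begin{proof}
The first bound in \eqref{loc1} is almost orthogonality. For $N\le1$ and
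$|y|\lec1/N$, including $y=i$, we have $|\p^kP_N\ga_N(y)|\lec N^kc_0(1/N)$.
Also $|\ga^\sharp(i)|\lec c_0(1)$. Hence
$\|\chi(\cga-\ga^\sharp)\|_{H^2}\lec n_0$. Together with (B1) and (B2), this
gives \eqref{loc3} and the rest of \eqref{loc1}.

For $L\ge1$, splitting $\ga$ at frequency $1/L$ gives
\[
 L^{-1/2}\|\cga\|_{L^2(|y|\le L)}\lec\sum_{1\le L'\le L}c_0(L')
 +\sum_{L'>L}\frac L{L'}c_0(L').
\]
Multiplying by $L^{-1/2}$ and summing, we get the first part of \eqref{loc2}.
Since $\cga/(y+i)\in L^2_+$, we have
$\Pi_-(\chi\cga)=[\Pi_-,(y+i)\chi]\,(\cga/(y+i))$. The commutator maps $L^2$ to
$H^2$, which proves the second part.

Finally, $i\p_tV=\psi W[D\ga]+|y|^{-1}|W|^2V$. Modulo $O(n_\s)$ in $H^\s$, the
first term equals $\psi S(D\ga^\sharp)$ by (B1) and (B2). This in turn equals
$|D|(\psi S\ga^\sharp)$ by \eqref{loc2}, and then $|D|V$ by \eqref{loc3}. The
cubic term is $O(n_{1/3}^3)=O(n_0)$ in $L^2$. It is $O(n_\s)$ in $H^{\s'}$,
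because multiplication by an $H^{1/2}$ function loses arbitrarily little
regularity.
\end{proof}

\subsection{Hankel operators}
We identify a function with the operator of multiplication by it, and put
\[
 H_g=\Pi g\Pi_-,\qquad T_g=\Pi g\Pi,\qquad T^-_g=\Pi_-g\Pi_-.
\]
Then we have the Leibniz rule
\EQ{\label{Leib}
 H_{fg}=H_fT^-_g+T_fH_g.}
We call $\fy$ \emph{co-analytic} if it is bounded and holomorphic in the lower
half-plane. In that case $H_\fy=0$, and
\EQ{\label{coan}
 \Pi\fy\Pi=\Pi\fy,\qquad\Pi_-\fy\Pi_-=\fy\Pi_-,\qquad
 T_\fy H_g=H_{\fy g}=H_gT^-_\fy.}
The trace and Hilbert--Schmidt classes are denoted by $S_1$ and $S_2$, and
$e\otimes g=\LR{\cdot,g}e$. For an operator $P$, let
$\|P\|_\circ=\sup_\chi\|P\chi(D)\|_{S_2}/\|\chi\|_{L^2}$. Applying $P$ to plane
waves, we see that
\EQ{\label{circ}
 \|f_1\Pi f_2\|_\circ+\|f_1\Pi_-f_2\|_\circ\lec\|f_1\|_{L^4}\|f_2\|_{L^4}.}
Given $0<\e<\frac13$, let $1-2/p_0=\e$, let
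$\Omega=\{|y|\le\frac18\}\cup\{|y|\ge8\}$, and put
\[
 \|e\|_*=\|e\|_{L^2}+\|e\|_{L^{p_0}}+\|e\|_{L^\I(\Omega)}.
\]
For an operator $K$, we let $\|K\|_*$ be the infimum of
$\sum\|e_l\|_*\|g_l\|_*$ over all expansions $K=\sum e_l\otimes g_l$ with
$e_l\in L^2_+$ and $g_l\in L^2_-$. It dominates the trace norm. Part (i) of the
next lemma is classical, see \cite{Pe,GG1}.

\begin{lem}\label{Han}
\begin{enumerate}
\item[(i)] $\|H_g\|_{S_2}\sim\|\Pi g\|_{\dot H^{1/2}}$, and
\[
 \|\hat g\|_{L^1(0,\I)}\lec\|H_g\|_{S_1}\lec\sum_NN\|P_Ng\|_{L^1}.
\]
\item[(ii)] $\|PH_g\|_{S_1}+\|H_gP^*\|_{S_1}\lec\|P\|_\circ\|g\|_{B^1_{2,1}}$,
and
\[
 \|f_1H_gf_2\|_{S_1}\lec\|g\|_{H^2}\|f_1\|_{L^2}\|f_2\|_{L^2}.
\]
\item[(iii)] Let $g$ be supported in $\cA$. Suppose that $k\in\{0,1,2\}$ of the
functions $f_1,f_2$ are supported in $\cA$ and that the others equal $1$. Then,
with $1/q=1-k/3$,
\[
 \|\Pi f_1H_gf_2\Pi_-\|_*\lec\|g\|_{B^{1+\e}_{q,1}}
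 \prod_{f_l\not\equiv1}\|f_l\|_{L^3}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
In Fourier variables, $H_g$ has the kernel $(2\pi)^{-1/2}\hat g(\xi+\eta)$,
where $\xi>0$ and $-\eta<0$ are the output and input frequencies. This gives the
$S_2$ norm. For the lower bound in (i), expand $H_g$ into rank one operators,
integrate the modulus of the kernel against $\xi^{-1}1_{\xi<\eta<2\xi}$, and use
the Schur test.

If $g$ has frequencies $\lec N$, then $H_g=\chi(D/N)H_g\chi(D/N)$ for a fixed
cut-off $\chi$. Factoring into two Hilbert--Schmidt operators gives the first
bound in (ii). It also follows that
\EQ{\label{packet}
 H_g=\int g(x)\,k_x^+\otimes k_x^-\,dx,\qquad
 k^\pm_x\in L^2_\pm,\qquad|k_x^\pm(y)|\lec N\LR{N(y-x)}^{-1}.}
Hence $\|fk_x^\pm\|_{L^a}^a\lec N^{a-1}(|f|^a*\Phi_N)(x)$ for $a\ge2$, where
$\Phi_N=N\LR{N\cdot}^{-2}$ is bounded in $L^1$. With $a=2$, the H\"older
inequality in $x$ gives the remaining bounds in (i) and (ii).

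For (iii) we take $a=p_0$ and apply \eqref{packet} to the inhomogeneous dyadic
pieces of $g$. If $f$ is supported in $\cA$, then
$\|\Pi(fk_x^+)\|_*\lec\|fk_x^+\|_{L^{p_0}}$, and likewise for $k_x^-$. If
$\frac16\le|x|\le6$, then $\|k_x^\pm\|_*\lec N^{1-1/p_0}$. For the other values
of $x$ we have $\|k_x^\pm\|_*\lec N$, while the dyadic piece of $g$ is
$O(N^{-10}\LR{x}^{-10}\|g\|_{L^1})$. So each piece costs
$N^{2-2/p_0}=N^{1+\e}$.
\end{proof}

\begin{lem}\label{com}
Let $\fy$ be bounded on $\R$, with three bounded derivatives on
$\frac18\le|y|\le8$. Let $f_1,f_2$ be supported in $\cA$, with
$\|f_l\|_{H^\s}\lec n_\s$ for $\s=0,\frac14$. Then each of the operators
\[
 \cga[\fy,\Pi]f_1f_2,\qquad f_1\Pi f_2[\fy,\Pi]\cga,\qquad
 f_1[\fy,\Pi]f_2\Pi\cga
\]
has trace norm $\lec n_0n_{1/4}^2$.
\end{lem}
\begin{proof}
The kernel of $[\fy,\Pi]$ is a constant times $(\fy(x)-\fy(y))/(x-y)$. Cut it
off smoothly to $x$ near $\cA$ and expand it in a Fourier series in $x$. This
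gives $\sum_le_l\otimes g_l$ with $|e_l|\lec1$ and
$|g_l|\lec\LR{l}^{-2}\LR{y}^{-1}$. The same holds with $x$ and $y$ exchanged.
By \eqref{loc2} and $H^{1/4}\subset L^4$, this proves the first two bounds. For
the third, note that if $|g|\le1$, then by \eqref{loc1}
\[
 \|\overline{\cga}\,\Pi(\bar f_2g)\|_{L^2}\lec
 \|\cga\|_{L^4(|y|\le8)}\|f_2\|_{L^4}+\|\LR{y}^{-1}\cga\|_{L^2}\|f_2\|_{L^1}
 \lec n_{1/4}^2.\qedhere
\]
\end{proof}

\section{Morawetz estimates}
The bounds in this section depend only on $E$. By persistence of regularity and
continuous dependence, we may assume in their proofs that $u(t)\in H^\I$. We
write
\[
 F=|u|^2u,\qquad Q(t)=\int_0^\I|u(t,r)|^4dr.
\]

\subsection{The basic estimate}
We use the multiplier that gives the Kato smoothing effect at the origin for the
free equation. Its nonlinear contribution turns out to have the good sign.

\begin{prop}\label{Mor}
We have
\[
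 \int_0^T\big(2|u(t,0)|^2+(\pi-2)Q(t)\big)dt\le2E,\qquad
 \int_0^T\|u\|_{L^6}^6dt\le CE^2,
\]
with an absolute constant $C$.
\end{prop}
\begin{proof}
Let $g[u](y)=\int_0^\I e^{iy\rho}\rho\tilde u(\rho)\,d\rho$ and
$M_1=\int\sgn(y)|g[u]|^2dy$. Then $|M_1|\le E$ and $g[u](0)=u(t,0)$. Since
$(\p_t+\p_y)g[u]=-ig[F]$,
\EQ{\label{dM1}
 \dot M_1=2|u(t,0)|^2+2\Im\int\sgn(y)g[F]\overline{g[u]}\,dy.}
We claim that the last term is at least $(\pi-2)Q$. By density it suffices to
check this for radial $u\in C_c^\I$.

Write $g=g_c+ig_s$, where $g_c$ and $g_s$ are the cosine and sine integrals, and
put $b(u_1,u_2)=\int_0^\I\overline{g_c[u_1]}\,g_s[u_2]\,dy$. The last term in
\eqref{dM1} equals $4\Re(b(u,F)-b(F,u))$. The classical formulas \cite{Wa}
\[
 \int_0^\I J_0(r\rho)\sin(y\rho)d\rho=(y^2-r^2)_+^{-1/2},\quad
 \int_0^\I J_0(r\rho)\cos(y\rho)d\rho=(r^2-y^2)_+^{-1/2}
\]
give, for $y>0$,
\[
 g_c[u]=u(0)+y\int_0^y\frac{u'(r)\,dr}{\sqrt{y^2-r^2}},\qquad
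 g_s[u]=-y\int_y^\I\frac{u'(r)\,dr}{\sqrt{r^2-y^2}}.
\]
With $k(r,r')=\int_0^{\pi/2}(r^2\cos^2\theta+r'^2\sin^2\theta)^{1/2}d\theta$, we
obtain
\[
 b(u_1,u_2)=-\bar u_1(0)\int_0^\I u_2'(r)r\,dr
 -\iint_{r<r'}k(r,r')\bar u_1'(r)u_2'(r')\,drdr'.
\]
We have $k(0,r')=r'$ and $k(r,r)=\pi r/2$, and $\p_rk=\p_{r'}k=\pi/4$ on the
diagonal. Integrating by parts in $r$ and then in $r'$, we get
\[
 b(u_1,u_2)=-\frac\pi2\int_0^\I\bar u_1\Big(ru_2'+\frac{u_2}2\Big)dr
 +\iint_{r<r'}K(r,r')\bar u_1(r)u_2(r')\,drdr',
\]
where $K=-\p_r\p_{r'}k$. Differentiation under the integral shows that $K\ge0$,
and
\[
 \int_r^\I K\,dr'=\frac\pi4,\qquad\int_0^{r'}K\,dr=1-\frac\pi4.
\]
The operator $r\p_r+\frac12$ is skew on $L^2(dr)$. So the first term of $b$
contributes
\[
 \pi\Re\int_0^\I\bar F\Big(ru'+\frac u2\Big)dr=\frac\pi4Q
\]
to $\Re(b(u,F)-b(F,u))$. The second term contributes
\[
 \iint_{r<r'}K\,\big(|u(r')|^2-|u(r)|^2\big)\Re\big(\bar u(r)u(r')\big)drdr'.
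\]
Since $|\alpha^2-\beta^2|\alpha\beta\le\frac12(\alpha^4+\beta^4)$ for
$\alpha,\beta\ge0$, its modulus is at most $Q/2$. This proves the claim, and
hence the first estimate.

Let $V_R=\psi_1W(R\,\cdot)$. Then $Q\sim\sum_RR^{-1}\|V_R\|_{L^4}^4$ and
$\|u\|_{L^6}^6\sim\sum_RR^{-1}\|V_R\|_{L^6}^6$. The Gagliardo--Nirenberg
inequality and the linear estimate \eqref{loc1} give
\[
 \|V_R\|_{L^6}^6\le C\|V_R\|_{H^{1/2}}^2\|V_R\|_{L^4}^4\le CE\|V_R\|_{L^4}^4.
\]
The second estimate follows.
\end{proof}

\subsection{Local smoothing}
\begin{lem}\label{LS0}
We have $\int_0^T\cL_0\,dt\lec1$.
\end{lem}
\begin{proof}
Let $\phi=\rho\tilde u$ and $\phi_F=\rho\tilde F$. For $\alpha>0$, put
\[
 \ell_\alpha=\iint\min\Big(\frac\rho{\rho'},\frac{\rho'}\rho\Big)^\alpha
 \phi(\rho)\bar\phi(\rho')\,d\rho d\rho'.
\]
By the Plancherel theorem in $\log\rho$, each $\ell_\alpha$ is equivalent to the
squared $H^{-1}(\R)$ norm of $x\mapsto e^x\phi(e^x)$. Since the $P_N$ annihilate
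constants, we have
$c_0(R)^2\lec R^{-1}\|\LR{y/R}^{-2}(\ga-\ga(0))\|_{L^2}^2$. Therefore
\[
 \cL_0\lec\Big\|\frac{\ga-\ga(0)}y\Big\|_{L^2}^2
 =\int_0^\I\Big|\int_\rho^\I\hat\ga\Big|^2d\rho=\ell_{1/2}\sim\ell_1.
\]
Let $k(\rho,\rho')=\sgn(\rho-\rho')/\max(\rho,\rho')$ and
$M_2=i\iint k\,\phi(\rho)\bar\phi(\rho')$. The Hardy inequality gives
$|M_2|\lec E$, and the equation gives
\[
 \dot M_2=|u(t,0)|^2-\ell_1+2\Re\iint k\,\phi_F(\rho)\bar\phi(\rho').
\]
Write $k=(\rho+\rho')^{-1}+k_1$. As a function of $\log(\rho/\rho')$, the kernel
$\rho k_1$ is integrable and of bounded variation. Convolution with it therefore
maps $H^{-1}$ to $L^2$, and the contribution of $k_1$ is
\[
 \lec\|\phi_F\|_{L^2(d\rho/\rho)}\,\ell_1^{1/2}\lec\|u\|_{L^6}^3\ell_1^{1/2}.
\]
The kernel $(\rho+\rho')^{-1}$ gives
$\int_0^\I(e^{-z|D|}F)(0)\overline{(e^{-z|D|}u)(0)}\,dz$. Now
\[
 (e^{-z|D|}u)(0)=\int_0^\I zr(z^2+r^2)^{-3/2}u(r)\,dr,
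\]
and this homogeneous kernel is bounded on $L^4(0,\I)$ and on $L^{4/3}(0,\I)$.
So this term is $O(Q)$. Integrating in time and using Proposition \ref{Mor}, we
obtain the lemma.
\end{proof}

The next section needs slightly more regularity than $\cL_0$ provides. It is
available because waves moving in the same direction almost conserve the $H^s$
norm when $s$ is small.

\begin{prop}\label{LSs}
There is $s=s(E)\in(0,\frac1{30}]$ such that $\int_0^T\cL_s\,dt\lec1$.
\end{prop}
\begin{proof}
Let $h_0(y)=\sgn(y)|y|^{2s-1}$. Let $h$ be a smooth odd function, equal to $0$
for $|y|\le1$ and to $h_0$ for $|y|\ge2$. Put
\[
 \cK=\sum_NNP_Nh(Ny)P_N,\qquad M_3=\LR{\cK\ga,\ga}.
\]
Then $|M_3|\lec E$. By \eqref{eqga}, \eqref{defL} and \eqref{part},
\EQ{\label{dM3}
 \dot M_3=\sum_NN^2\int h'(Ny)|\ga_N|^2dy+2\Im\LR{f,\cK\ga}
 \le-c\cL_s+C\cL_0+\sum_R\frac{I_R}R.}
Here $c,C>0$ are independent of $s$, and $I_R$ is the rescaled version of
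\[
 I=\Im\int\vt^6|W|^2W\,\overline{W[\cK\ga]}\,dy.
\]
We call a term \emph{admissible} if it is $O(n_0n_s^{1+2s})$, with a constant
that may depend on $s$.

Let $V=\psi_1W$, and let $\mu$ be the odd function equal to
$\sum_{N\ge1}N^{2s}p(\xi/N)^2$ for $\xi>0$. On the support of $\vt$ we have
\EQ{\label{WK}
 W[\cK\ga]=h_0\,\mu(D)V+O_{L^2}(n_0).}
Indeed, the terms of $\cK$ with $N\lec1$ are $O(n_0)$ by (B2). For $N\gg1$ we
have $Nh(Ny)=N^{2s}h_0$ near that support. Replacing $W$ by $S$ through (B1),
and commuting $P_N$ with $h_0$, costs $N^{2s-1}\|\LR{y}^{-2}\ga_N\|_{L^2}$, which
sums to $O(c_0)$. Since $h_0$ and $\mu$ are odd, what remains is
$h_0\mu(D)(\psi_1S\ga^\sharp)$ up to an error of the same size. Now \eqref{WK}
follows from \eqref{loc3}.

The error in \eqref{WK} contributes $O(n_0n_{1/3}^3)$ to $I$, which is
admissible by \eqref{intp}. Let $\zeta=\vt^6h_0$. After symmetrization, the main
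term is a constant multiple of
\EQ{\label{quart}
 \int\hat\zeta(\xi_0)\,\mu_*\,
 \hat V(\xi_1)\overline{\hat V(\xi_2)}\hat V(\xi_3)\overline{\hat V(\xi_4)},
 \qquad\mu_*=\sum_{l=1}^4(-1)^l\mu(\xi_l),}
integrated over $\xi_0+\xi_1-\xi_2+\xi_3-\xi_4=0$. Let
$N_1\ge N_2\ge N_3\ge N_4$ be the dyadic sizes of
$\LR{\xi_1},\dots,\LR{\xi_4}$, and let $a_N$ be the $L^2$ norm of $\hat V$ on
$\LR{\xi}\sim N$. For fixed $\xi_0$, the integral of the modulus of the four
factors over a dyadic block is $\lec(N_3N_4)^{1/2}\prod_la_{N_l}$. We split
\eqref{quart} into three regions.

\emph{Region 1: $N_4\le\max(N_1^{1/2},100\LR{\xi_0})$.} We use
$|\mu_*|\lec N_1^{2s}$, $N_1\lec\LR{\xi_0}N_2$ and the rapid decay of
$\hat\zeta$. The contribution is $\lec\|V\|_{L^2}\|V\|_{H^{3/10}}^3$, which is
admissible. Outside this region we have $N_1\sim N_2$ and $|\xi_l|\gg|\xi_0|$
for $1\le l\le4$.

\emph{Region 2: an even number of $\xi_1,\dots,\xi_4$ are negative.} By the
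constraint, each of $\xi_1,\xi_3$ can be paired with one of $\xi_2,\xi_4$ having
the same sign. Since $\sum p(\xi/N)^2=1$, this gives
$|\mu_*|\lec sN_1^{2s}\log(2N_1/N_4)$. So the contribution is
\[
 \lec s\sum_NN^{2s}a_N^2\Big(\sum_{N'\le CN}N'^{1/2}\log(2CN/N')\,a_{N'}\Big)^2.
\]
By \eqref{loc1} and \eqref{loc3}, $V$ is the sum of a function of size $c_s$ in
$H^s$ and a function of size $n_0$ in $H^1$. Hence the inner sum is
$\lec N^{1/2-s}c_s+n_0\log(2N)$. The contribution is therefore at most
$C(E)s\,c_s^2+O(n_0^2n_{1/10}^2)$, with $C(E)$ independent of $s$. The last term
is admissible.

\emph{Region 3: an odd number of $\xi_1,\dots,\xi_4$ are negative.} Then
\[
 \Phi=|\xi_1|-|\xi_2|+|\xi_3|-|\xi_4|\quad\text{satisfies}\quad
 |\Phi|\gtrsim N_4\ge N_1^{1/2}.
\]
Let $\mathcal C$ be the integral \eqref{quart} over this region, with $\mu_*$
replaced by $i\mu_*/\Phi$. This quadrilinear form is bounded by the $L^2$ norm
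of the factor of lowest frequency times the $H^{1/6}$ norms of the other three.
By \eqref{eqV}, the contribution of the region is $\dot{\mathcal C}$ plus four
terms in which one factor $V$ is replaced by $G$. These terms, as well as
$\mathcal C$, are $O(n_0n_{1/4}^3)$, which is admissible. By Lemma \ref{sum}, the
sum of $|\mathcal C|$ over all scales is bounded.

We insert these bounds in \eqref{dM3} and fix $s$ so that $C(E)s\le c/4$. For any
$\delta>0$, the Young inequality and \eqref{sumn} give
\[
 \sum_RR^{-1}n_0n_s^{1+2s}\le\delta\cL_s+C_\delta\cL_0.
\]
Hence a bounded function of time has derivative at most
$-\frac c2\cL_s+C\cL_0$. Lemma \ref{LS0} completes the proof.
\end{proof}

\section{Trace class bounds on the Hankel operator}
From now on $T<\I$, the number $s$ is that of Proposition \ref{LSs}, and the
norm $\|\cdot\|_*$ is taken with $\e=s/8$. Constants may also depend on $T$ and
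$\|u_0\|_{H^m}$. Since the data are not assumed to decay, we subtract the free
solution:
\[
 \ga^0(t,y)=\ga(0,y-t),\qquad\tga=\ga-\ga^0.
\]
The goal of this section is the following result.

\begin{prop}\label{trace}
\begin{enumerate}
\item[(i)] The operators $H_{\tga(t)}$, $0\le t<T$, are bounded in $S_1$. For
every $\eta>0$ there is $n$ such that each of them is within distance $\eta$ in
$S_1$ of an operator of rank at most $n$.
\item[(ii)] For every $R$ there is a function $O_R(t)\ge0$ such that
\[
 \int_0^TO_R\,dt\lec R,\qquad
 \sup_{R/2\le|x|\le2R}|u|\lec R^{-1/2}\big(O_R+n_0(R)\big)+1.
\]
\end{enumerate}
The implicit constants are independent of $R$.
\end{prop}

\subsection{The approximate Lax pair}
For operators, let $\cT K=\p_tK+[\p_y,K]$. Thus $\cT H_\ga=-iH_f$. At scale $1$,
put
\[
 v=\vt^2W,\qquad A_1=T_{\vt v}T_{\vt\bar v},\qquad B_1=T^-_{\vt^2|v|^2}.
\]
Define $A_R$ and $B_R$ by scaling, with the factor $R^{-1}$, and let
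$A=\sum_RA_R$ and $B=\sum_RB_R$. The supports have bounded overlap. Hence $A$ and
$B$ are self-adjoint, strongly continuous in $t$, and of norm
$\lec\|u\|_{L^\I}^2$. For the same reason, \eqref{circ} gives
\EQ{\label{Acirc}
 \|A\|_\circ+\|B\|_\circ\lec Q^{1/2}.}

\begin{lem}\label{Lax}
There is an operator $\cN=\sum_R\cN_R$ such that
\EQ{\label{eqLax}
 \cT(H_\ga+i\cN)=-i(AH_\ga+H_\ga B)+O_{S_1}(\cL_s).}
After rescaling, $\cN_R$ is given by \eqref{defN} below and satisfies
$\|\cN_R\|_*\lec n_s(R)^{2+2s}$. Moreover, $\cN$ extends to a continuous map
from $[0,T]$ to $S_1$.
\end{lem}
\begin{proof}
By \eqref{part}, $f$ is the sum over all scales of the rescaled copies of
$f_1=\frac12W^*(|v|^2v)$. We write $K\equiv K'$ if
$\|K-K'\|_{S_1}\lec n_s^{2+2s}$. By \eqref{sumn}, the equation \eqref{eqLax}
follows once we show that
\EQ{\label{Lax1}
 H_{f_1}\equiv A_1H_\ga+H_\ga B_1+\cT\cN_1.}
We set $\s_0=\frac16+\frac s4$, so that $H^{\s_0}\subset B^\e_{3,1}$. By
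\eqref{intp},
\EQ{\label{ok}
 n_sn_{1/4}^2+n_{1/6+s/3}^3\lec n_s^{2+2s}.}

\emph{Step 1: The algebraic identity.} Since $v(-r)=-iv(r)$ for $r>0$, we have
$\frac12S^*(|v|^2v)=|v|^2v$. The adjoints of (B1) and (B2) then give
\[
 \sum_NN\|P_N(f_1-|v|^2v)\|_{L^1}\lec\||v|^2v\|_{B^\e_{1,1}}
 \lec\|v\|_{H^{\s_0}}^3.
\]
By Lemma \ref{Han}(i), and by applying \eqref{Leib} twice,
\EQ{\label{three}
 H_{f_1}\equiv H_{|v|^2v}
 =H_vT^-_{|v|^2}+T_vT_{\bar v}H_v+T_vH_{\bar v}T_v^-.}
For the Szeg\H o equation the last term vanishes, and this is the Lax pair of
\cite{GG1}.

\emph{Step 2: The resonant terms.} By \eqref{loc3}, and by \eqref{loc2} for the
reflected part of $S\cga$, we have $H_v=H_{\vt^2\cga}+H_\beta$ with
$\|\beta\|_{H^{1+s}}\lec n_s$. By Lemma \ref{Han}(ii) and \eqref{circ}, $\beta$
contributes $O(n_sn_{1/4}^2)$ to the first two terms of \eqref{three}. Since
$H_\ga=H_{\cga}$, we have
\begin{align*}
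 H_{\vt^2\cga}T^-_{|v|^2}-H_\ga B_1&=-\Pi\cga[\vt^2,\Pi]|v|^2\Pi_-,\\
 T_vT_{\bar v}H_{\vt^2\cga}-A_1H_\ga
 &=-\Pi v\Pi\bar v[\vt^2,\Pi]\cga\Pi_-
   -\Pi v[\vt,\Pi]\vt\bar v\Pi\cga\Pi_-.
\end{align*}
These are $\equiv0$ by Lemma \ref{com}.

\emph{Step 3: The non-resonant term.} Write $v=X+Y$, where $X=\psi_1\Pi v$ and
$Y=\psi_1\Pi_-v$. Since $1-\psi_1$ vanishes near the support of $v$,
\[
 \|\Pi_-X\|_{H^2}+\|\Pi Y\|_{H^2}\lec\|v\|_{L^2}\lec n_0.
\]
By Lemma \ref{Han}(ii), we may replace $H_{\bar v}$ by $H_{\bar Y}$ in the last
term of \eqref{three}. For the same reason we may discard any product that
begins or ends with $H_Y$ and contains two further factors from
$X,Y,\bar Y$. Using \eqref{Leib} to move the factors $Y$ into the symbol, we get
\EQ{\label{nonres}
 T_vH_{\bar v}T_v^-\equiv\Pi XH_{g_1}X\Pi_-+\Pi XH_{g_2}+H_{g_2}X\Pi_-+H_{g_3},}
where $g_1=\bar Y$, $g_2=|Y|^2$ and $g_3=|Y|^2Y$.

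By \eqref{eqV}, the functions $X$ and $Y$ move in opposite directions:
\[
 (\p_t+\p_y)X=G_+,\qquad(\p_t-\p_y)Y=G_-.
\]
All of $X,Y,G_\pm$ are supported in the support of $\psi_1$, and their
$H^{\s_0}$ norms are $\lec n_{1/6+s/3}$. Let
$\nu_l(y)=\frac12\psi_2(y)\int_{-\I}^yg_l$. Then
\[
 (\p_t+\p_y)\nu_l=g_l+\nu_l^\flat,\qquad
 \nu_l^\flat=\frac{\psi_2}2\int_{-\I}^y(\p_t-\p_y)g_l
 +\frac{\psi_2'}2\int_{-\I}^yg_l.
\]
The function $(\p_t-\p_y)g_l$ is obtained from $g_l$ by replacing one factor $Y$
at a time by $G_-$. So $\nu_l$ and $\nu_l^\flat$ have norm
$\lec n_{1/6+s/3}^l$ in $B^{1+\e}_{3/l,1}$. We define
\EQ{\label{defN}
 \cN_1=\Pi XH_{\nu_1}X\Pi_-+\Pi XH_{\nu_2}+H_{\nu_2}X\Pi_-+H_{\nu_3}.}
Lemma \ref{Han}(iii) and \eqref{ok} give $\|\cN_1\|_*\lec n_s^{2+2s}$. The
operator $\cT\cN_1$ equals the right hand side of \eqref{nonres}, plus terms of
the form \eqref{defN} with one $X$ replaced by $G_+$ or with $\nu_l$ replaced by
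$\nu_l^\flat$. These terms are $\equiv0$ by the same lemma. This proves
\eqref{Lax1}.

\emph{Step 4: Continuity up to $T$.} The solution is bounded in $H^{1/2}$, and
$\p_tu$ is bounded in $H^{-1/2}$. Hence $u$ extends to $C([0,T];H^\s)$ for every
$\s<\frac12$. Let $v_R$ be the function $v$ at scale $R$. Then
$v_R\in C([0,T];H^{\s_0})$, so each $\cN_R$ is continuous on $[0,T]$ in $S_1$.
By interpolation,
\[
 \|\cN_R\|_{S_1}\lec\|v_R\|_{H^{\s_0}}^3
 \lec\|v_R\|_{L^2}\,n_{3\s_0/2}(R)^2.
\]
By \eqref{eqV} we have $|\p_t\|v_R\|_{L^2}^3|\lec R^{-1}n_0(R)^3$. Lemmas
\ref{sum} and \ref{LS0} then give $\sum_R\sup_t\|v_R\|_{L^2}^3<\I$. Since
$\sum_Rn_{3\s_0/2}(R)^2\lec1$, the series $\sum_R\cN_R$ converges in $S_1$,
uniformly in $t$.
\end{proof}

\subsection{The weighted evolution}
To see that a wave spends only a time $O(R_0)$ at distance $R_0$ from the origin,
we insert a co-analytic weight. Given $R_0$, let
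\EQ{\label{weights}
 \fy=\Big(\frac y{R_0}-i\Big)^{2i},\qquad\la=\frac i{y-iR_0},\qquad
 \ka=\frac{R_0^{1/2}}{y-iR_0}.}
These functions are co-analytic, and
\[
 |\fy|\sim1,\qquad\fy'=2\la\fy,\qquad\Re\la=-|\ka|^2.
\]
Uniformly in $R_0$, we have $|\p^k\fy|\lec|y|^{-k}$,
$|\p^k\la|\lec|y|^{-1-k}$ and $|\p^k\ka|\lec|y|^{-1/2-k}$. We also allow the
trivial weight $\fy=1$, $\la=\ka=0$.

\begin{lem}\label{wLax}
The operator $Z=T_\fy(H_{\tga}+i\cN)$ satisfies
\EQ{\label{eqZ}
 \cT Z=(T_\la-iA)Z+Z(T^-_\la-iB)+\mathcal R,\qquad
 \|\mathcal R\|_{S_1}\lec\cL_s+Q+1,}
uniformly in $R_0$. Moreover, $\|T_\ka T_\fy\cN T^-_\ka\|_{S_1}\lec\cL_s$.
\end{lem}
\begin{proof}
Multiply \eqref{eqLax} by $T_\fy$, and use $\cT H_{\ga^0}=0$,
$\cT T_\fy=2T_\la T_\fy$ and \eqref{coan}. Apart from the error in
\eqref{eqLax}, the remainder $\mathcal R$ is a linear combination of
\begin{gather*}
 [T_\fy,A]H_\ga,\qquad AT_\fy H_{\ga^0},\qquad T_\fy H_{\ga^0}B,\\
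 T_\la T_\fy\cN,\qquad T_\fy\cN T^-_\la,\qquad AT_\fy\cN,\qquad T_\fy\cN B.
\end{gather*}
With $w=\vt v$, \eqref{coan} gives
\[
 [T_\fy,A_1]H_\ga=\Pi w[\fy,\Pi]\bar w\Pi\cga\Pi_-
 +\Pi w\Pi\bar w[\fy,\Pi]\cga\Pi_-.
\]
By Lemma \ref{com}, \eqref{ok} and \eqref{sumn}, the first term in the list is
$O(\cL_s)$. The next two are $O(Q^{1/2})$ by \eqref{coan}, \eqref{Acirc} and
Lemma \ref{Han}(ii), because $H^m\subset B^1_{2,1}$.

By \eqref{coan}, composing \eqref{defN} with co-analytic Toeplitz operators on
either side only multiplies the outermost factor $X$ or $\nu_l$ by their
symbols. These factors are supported in $\cA$, where the symbols are smooth.
Hence $\|T_\fy\cN_R\|_*\lec n_s^{2+2s}$ after rescaling, and each of
\[
 T_\la T_\fy\cN_R,\qquad T_\fy\cN_RT^-_\la,\qquad T_\ka T_\fy\cN_RT^-_\ka
\]
is $O(R^{-1}n_s^{2+2s})$ in $S_1$. These bounds sum to $O(\cL_s)$.

For the last two terms, take $R=1$ and $e\in L^2_+$. If
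$\frac1{16}<R'<16$, then $\|A_{R'}e\|_{L^2}\lec\|e\|_{L^{p_0}}$, because
$v_{R'}$ is bounded in every $L^a$ with $a<\I$. For the other scales, $v_{R'}$ is
supported in $\Omega$ after scaling back. Arguing as for \eqref{Acirc}, their sum
contributes $\lec Q^{1/2}\|e\|_{L^\I(\Omega)}$. The same holds for $B$. Thus the
last two terms are bounded by
\[
 \sum_R\big(R^{-1}+R^{-1/2}Q^{1/2}\big)n_s(R)^{2+2s}\lec\cL_s+Q,
\]
where we used the Cauchy--Schwarz inequality and Lemma \ref{sum}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{trace}]
Let $U_\pm(t,\tau)$ be the propagators on $L^2_\pm$ of the linear equations
\[
 (\p_t+\p_y)e=(T_\la-iA)e,\qquad(\p_t+\p_y)e=(T^-_{\bar\la}+iB)e.
\]
For either equation, $\frac d{dt}\|e\|_{L^2}^2=-2\|\ka e\|_{L^2}^2$. The operator
$Z(t)$ is continuous in $S_2$, so \eqref{eqZ} gives
\EQ{\label{Duh}
 Z(t)=U_+(t,0)Z(0)U_-(t,0)^*
 +\int_0^tU_+(t,\tau)\mathcal R(\tau)U_-(t,\tau)^*d\tau.}
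We have $\|Z(0)\|_{S_1}\lec1$, since $\tga(0)=0$. Propositions \ref{Mor} and
\ref{LSs} give $\int_0^T\|\mathcal R\|_{S_1}dt\lec1$.

For the trivial weight, $U_\pm$ are unitary. So $U_+(0,t)Z(t)U_-(0,t)^*$ extends
continuously to $[0,T]$ in $S_1$, and so does $\cN(t)$. A compact subset of
$S_1$ is uniformly approximable by operators of bounded rank. This proves (i).

For the weight \eqref{weights}, we expand $Z(0)$ and $\mathcal R(\tau)$ in
\eqref{Duh} into rank one operators, and use
\[
 \|T_\ka(e\otimes g)T^-_\ka\|_{S_1}\le\|\ka e\|_{L^2}\|\ka g\|_{L^2}.
\]
The Cauchy--Schwarz inequality in $t$ and the dissipation identity give
$\int_0^T\|T_\ka ZT_\ka^-\|_{S_1}dt\lec1$. By \eqref{coan} and the last assertion
of Lemma \ref{wLax}, the function
\[
 O_{R_0}=R_0\|H_{\ka^2\fy\tga}\|_{S_1}
\]
satisfies $\int_0^TO_{R_0}dt\lec R_0$.

To prove the pointwise bound, rescale to $R_0=1$ and let $g=\tga-\tga(i)$. By
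Lemma \ref{Han}(i), $\|\Pi(\ka^2\fy g)\|_{L^\I}\lec O_1$. On the other hand,
\[
 \Pi_-(\ka^2\fy g)=[\Pi_-,(y+i)\ka^2\fy]\,\frac g{y+i}.
\]
For $|y|\le4$ this is $O(\|\LR{y}^{-1}g\|_{L^2})$, since $(y+i)\ka^2\fy$ is
bounded and Lipschitz. Thus \eqref{loc2} and \eqref{loc3}, applied to $\tga$,
give $|W[\tga]|\lec O_1+n_0[\tga]$ on $\cA$. Here $n_0[\tga]$ is the norm $n_0$
computed for $\tga$. Finally, the free solution is bounded, and
$n_0[\ga^0](R)\lec R^{1/2}$. The latter follows from
$c_0[\ga^0](R)\lec\min(R^{m-1/2},1)$ and $m>1$. This proves (ii).
\end{proof}

\section{Global existence}
We keep $T<\I$, and show that $u$ is bounded in $H^m$ on $[0,T)$. Recall that
$u(t)\to u(T)$ in $L^2$ and weakly in $H^{1/2}$. Let $E_T=E(u(T))\le E$. For
$\La>0$, put $u_\La=e^{-|D|/\La}u$ and $z=u-u_\La$. We measure the energy below
frequency $\La$ by
\EQ{
 \cE(t,\La)=\La\LR{z,u}+\tfrac12\|u_\La\|_{L^4}^4.}
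The Poisson semigroup contracts $L^4$, so the second term is nondecreasing in
$\La$. The first term is the quadratic form with symbol $\La(1-e^{-\theta})$,
where $\theta=\rho/\La$. Since
$1-e^{-\theta}-\theta e^{-\theta}\gtrsim(1-e^{-\theta})^2$, we get
\EQ{\label{mono}
 \La\p_\La\cE\gtrsim\La\|z\|_{L^2}^2>0.}
As $\La\to\I$, $\cE(t,\La)$ increases to $E$ if $t<T$, and to $E_T$ if $t=T$.
For fixed $\La$ it is continuous on $[0,T]$. Finally, put
\[
 \Theta(t,\La)=\|u_\La\|_{L^\I}^2+\sup_{|x|\ge1/\La}|u||u_\La|.
\]

\subsection{A logarithmic inequality with small constant}
\begin{lem}\label{log}
For every $\delta>0$ there are $\eta_0>0$, $\La_0\ge2$, $t_0<T$ and a function
$\Gamma(t,\La)$, nondecreasing in $\La$, with the following properties. For
$\La\ge\La_0$,
\[
 \int_{t_0}^T\Gamma(t,\La)\,dt\le\delta\log\La+C_\delta.
\]
Moreover, $\Theta(t,\La)\le\Gamma(t,\La)$ whenever $t_0\le t<T$, $\La\ge\La_0$
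and $\cE(t,\La)\le E_T+\eta_0$.
\end{lem}
\begin{proof}
Let $\eta\in(0,1)$ be small. The implicit constants in this proof do not depend
on $\eta$. Take $n\ge1$ from Proposition \ref{trace}(i), and put
$\eta_0=\eta^2/n$. Choose $\La_0$ so large that $\cE(T,\La_0)\ge E_T-\eta_0$ and
\[
 \|(1-e^{-\rho/\La_0})\hat\ga(0)\|_{L^1}\le\eta,\qquad
 \|(1-e^{-D/\La_0})\ga(0)\|_{\dot H^{1/2}}^2\le\eta_0.
\]
Then choose $t_0$ so that $\cE(t,\La_0)\ge E_T-2\eta_0$ for $t\ge t_0$, and
$\int_{t_0}^T\cL_0\,dt\le\eta$. We prove two pointwise bounds. In both of them,
$R$ is the dyadic size of $\max(|x|,1/\La)$.

\emph{The first bound.} Let $(t,\La)$ be as in the statement, and put
$\chi(\rho)=e^{-\rho/\La}-e^{-\rho/\La_0}\in[0,1]$. The quadratic parts of
$\cE(t,\La)$ and $\cE(t,\La_0)$ differ by the symbol
\[
 \rho\int_0^1\big(e^{-\tau\rho/\La}-e^{-\tau\rho/\La_0}\big)d\tau
 \ge\tfrac12\rho\chi(\rho).
\]
Hence
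\EQ{\label{smallE}
 \int_0^\I\rho\chi|\hat\ga|^2d\rho\lec\eta_0.}
It follows that $\|H_{\chi(D)\tga}\|_{S_2}^2\lec\eta_0$. On the other hand,
\[
 H_{e^{-D/\La}\tga}=e^{-|D|/\La}H_{\tga}\,e^{-|D|/\La},
\]
and likewise for $\La_0$. So $H_{\chi(D)\tga}$ is within distance $2\eta$ in
$S_1$ of an operator of rank at most $2n$. Separating its $2n$ largest singular
values, we obtain
\[
 \|H_{\chi(D)\tga}\|_{S_1}\lec(n\eta_0)^{1/2}+\eta\lec\eta.
\]
By Lemma \ref{Han}(i) and the choice of $\La_0$, $\|\chi\hat\ga\|_{L^1}\lec\eta$.
Then \eqref{defW} gives $|u_\La-u_{\La_0}|\lec\eta|x|^{-1/2}$. By \eqref{smallE}
and the Cauchy--Schwarz inequality, we also have
\[
 |u_\La-u_{\La_0}|\le\int_0^\I\rho^{1/2}\chi|\hat\ga|\,d\rho\lec\eta\La^{1/2}.
\]
Since $|u_{\La_0}|\lec\La_0^{1/2}$, we conclude that
\EQ{\label{pt1}
 |u_\La(x)|\lec\eta R^{-1/2}+\La_0^{1/2}.}

\emph{The second bound.} The Poisson kernel centered at $x$ gives the annulus
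$|x'|\sim R'$ a mass $\lec\min(R/R',(R'/R)^2)$. Put
\[
 \tilde O_R=\sum_{R'}\min(R/R',R'/R)^{3/2}O_{R'},\qquad
 \ell=(\cL_0\log\La)^{1/2}+1.
\]
Proposition \ref{trace}(ii) and \eqref{logn} give $\int_0^T\tilde O_Rdt\lec R$
and
\EQ{\label{pt2}
 |u_\La(x)|+1_{|x|\ge1/\La}|u(x)|\lec R^{-1/2}\tilde O_R+\ell.}

For $|x|\ge1$, both $u$ and $u_\La$ are $O(1)$ by \eqref{defW}, because
$\|\hat\ga\|_{L^1}\lec1$ by Proposition \ref{trace}(i). For $|x|\le1$ we
distinguish two cases. If $R^{-1/2}\tilde O_R\le\ell$, we use \eqref{pt2} for
both factors in $\Theta$. Otherwise we use \eqref{pt1} for one factor $u_\La$ and
\eqref{pt2} for the other factor. This gives $\Theta\le\Gamma$, where
\[
 \Gamma=C\Big(\eta\sum_{1/(2\La)\le R\le1}\frac{\tilde O_R}R
 +\La_0^{1/2}\sum_{R\le1}\frac{\tilde O_R}{R^{1/2}}+\cL_0\log\La+1\Big).
\]
Its integral over $(t_0,T)$ is $\lec\eta\log\La+\La_0^{1/2}$. It remains to take
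$\eta$ small in terms of $\delta$.
\end{proof}

\subsection{Non-concentration of the energy}
\begin{lem}\label{flux}
There is a continuous function $\omega\in L^1(0,T)$ such that, for all $\La>0$,
\[
 |\p_t\cE|\le C\Theta\,\La\|z\|_{L^2}^2+\omega(t).
\]
\end{lem}
\begin{proof}
Let $F=|u|^2u$ and $F_\La=|u_\La|^2u_\La$. The equation gives
\[
 \p_t\cE=2\La\Im\LR{F,z}+2\Im\LR{|D|u_\La+e^{-|D|/\La}F,\ F_\La}.
\]
Since $\Im(F\bar z)=|u|^2\Im(u_\La\bar z)$, we deduce that
\[
 \p_t\cE=2\Im\LR{F_\La,\La z-|D|u_\La}
 +O\Big(\La\int|u_\La|(|u|+|u_\La|)|z|^2dx+\|u\|_{L^6}^6\Big).
\]
The symbol $\La(1-e^{-\theta}-\theta e^{-\theta})$ of $\La z-|D|u_\La$ is
$O(\rho(1-e^{-\theta}))$. Also $\|\nabla u_\La\|_{L^2}\le\La\|z\|_{L^2}$. So the
first term is
\[
 \lec\|\nabla F_\La\|_{L^2}\|z\|_{L^2}\lec\Theta\La\|z\|_{L^2}^2.
\]
The part $|x|\ge1/\La$ of the integral obeys the same bound. The part
$|x|<1/\La$ is $\lec\int(|u|^4+|u_\La|^4)|x|^{-1}dx$. This is $O(Q)$, because the
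maximal function is bounded on $L^4(\R^2,|x|^{-1}dx)$. We take
$\omega=C(Q+\|u\|_{L^6}^6)$, which is integrable by Proposition \ref{Mor}.
\end{proof}

\begin{prop}\label{noloss}
We have $E_T=E$.
\end{prop}
\begin{proof}
Suppose that $E_T<E$. Apply Lemma \ref{log} with a small $\delta$, and fix
$0<\eta_1<\min(\eta_0,E-E_T)$. Choose $t_1\in(t_0,T)$ so that
$\int_{t_1}^T\omega<\eta_1/2$ and $\cE(t,\La_0)<E_T+\eta_1/2$ for $t\ge t_1$. By
\eqref{mono} and the implicit function theorem, the relation
\[
 \cE(t,\La(t))=E_T+\eta_1-\int_{t_1}^t\omega
\]
defines a $C^1$ function $\La(t)>\La_0$ on $[t_1,T)$. For each fixed $\La$, we
have $\cE(t,\La)\to\cE(T,\La)\le E_T$ as $t\to T$. Hence $\La(t)\to\I$.

We differentiate the relation and use \eqref{mono} with Lemmas \ref{flux} and
\ref{log}. This gives
\[
 \frac d{dt}\log\La(t)\le C\Gamma(t,\La(t)),
\]
where $C$ is an absolute constant. So $\La^*(t)=\max_{[t_1,t]}\La$ satisfies
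\[
 \log\La^*(t)\le\log\La(t_1)+C\delta\log\La^*(t)+CC_\delta.
\]
If $C\delta\le\frac12$, then $\La(t)$ is bounded, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By time reversal it suffices to consider $t>0$. Suppose that the maximal time of
existence $T$ is finite. By Proposition \ref{noloss}, $\cE(t,\La)\le E=E_T$ for
all $t$ and $\La$. So the conclusion of Lemma \ref{log} holds for all $t\ge t_0$
and $\La\ge\La_0$.

Let $\alpha=\frac12\min(m-1,1)$. The Sobolev embedding gives
$\|u-u_\La\|_{L^\I}\lec\La^{-\alpha}\|u\|_{H^m}$. For $t\in(t_0,T)$, put
\[
 J(t)=\La_0+\max_{[t_0,t]}\|u\|_{H^m},\qquad\La=J(t)^{1/\alpha}.
\]
Then $\|u\|_{L^\I}^2\le2\Gamma(\cdot,\La)+C$ on $[t_0,t]$. By \eqref{Gron},
\[
 \log J(t)\le\frac{C\delta}\alpha\log J(t)+C',
\]
where $C$ depends only on $m$, and $C'$ is independent of $t$. Taking $\delta$
small, we find that $u$ is bounded in $H^m$ on $[0,T)$. This contradicts the
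maximality of $T$, so the solution is global.

The bounds \eqref{ST} follow from Proposition \ref{Mor}, applied on arbitrary
time intervals, since $\int|u|^4|x|^{-1}dx=2\pi Q$.
\end{proof}

\end{document}
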